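\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathscr A}
\newcommand{\cC}{\mathscr C}
\newcommand{\cF}{\mathscr F}
\newcommand{\cK}{\mathscr K}
\newcommand{\cM}{\mathscr M}
\newcommand{\cO}{\mathscr O}
\newcommand{\cV}{\mathscr V}
\newcommand{\et}{\mathrm{et}}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\pagestyle{plain}
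\title{THE GROUP $SK_2$ OVER FUNCTION FIELDS OF SURFACES OVER FINITE FIELDS AND OF $p$-adic CURVES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be the function field of a surface over a finite field of characteristic $p$, or of a curve over a $p$-adic field. Let $A$ be a central simple $F$-algebra of index prime to $p$. We show that the reduced norm $K_2(A)\to K_2(F)$ is an isomorphism. This proves the prime-to-$p$ part of Matsukawa's conjecture for two-dimensional global fields of characteristic $p$. We deduce it from a Quillen--Lichtenbaum theorem for $A$ in all degrees.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field and $A$ a central simple $F$-algebra. For $i=1,2$ there is a reduced norm $\Nrd:K_i(A)\to K_i(F)$, due to Suslin for $i=2$ (\cite{Su}). It commutes with field extensions and is an isomorphism when $A$ is split. Its kernel is denoted by $SK_i(A)$. The kernel and the cokernel are killed by the index $\ind(A)$.

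If $\ind(A)$ is square-free and invertible in $F$, then $SK_2(A)=0$ (\cite{KL}, see also \cite{MS2}). For arbitrary index the answer depends on $F$. Merkurjev and Suslin conjectured that $SK_2(A)=0$ over local and global fields (\cite[Remark 17.5]{MS}). This was recently proved by Matsukawa. Recall that a $0$-dimensional local field is a finite field, and an $m$-dimensional local field is a complete discretely valued field whose residue field is an $(m-1)$-dimensional local field.

\begin{theorem}[\cite{Ma}]
Let $F$ be a global field or a local field of dimension at most two. Then $SK_2(A)=0$ for every central simple $F$-algebra $A$.
\end{theorem}

Matsukawa conjectured that the same holds over two- and three-dimensional global fields (\cite[Conjecture 5.3.5]{Ma}). In positive characteristic, the two-dimensional global fields are the function fields of surfaces over finite fields. They have cohomological dimension three, as do the function fields of $p$-adic curves. In this dimension a conjecture of Suslin predicts that $SK_1(A)=0$. Bhaskhar proved this over $p$-adic curves for algebras of odd prime exponent $\ell\neq p$, when $F$ contains the $\ell^2$-th roots of unity (\cite{Bh}).

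Our result is the following. For a fixed prime $\ell$, we write $K^{\et}(A)$ for the global sections of the \'etale hypersheafification of $L\mapsto K(A_L)_{(\ell)}$ on $\Spec F$.

\begin{theorem}[cf. Theorems \ref{ql} and \ref{main}]\label{intro}
Let $(F,d)$ be one of the following.

a) $F$ is the function field of a surface over a finite field of characteristic $p$, and $d=3$.

b) $F$ is the function field of a curve over an $m$-dimensional local field, $m\geq1$, whose last residue field has characteristic $p$, and $d=m+2$.

\noindent Let $A$ be a central simple $F$-algebra.

i) For every prime $\ell\neq p$, the map $K_n(A)_{(\ell)}\to K_n^{\et}(A)$ is bijective for $n\geq d-2$ and injective for $n=d-3$.

ii) If $p\nmid\ind(A)$ and $d\leq4$, then $SK_2(A)=0$.

iii) If $p\nmid\ind(A)$ and $d=3$, then $\Nrd:K_2(A)\to K_2(F)$ is an isomorphism, and $SK_1(A)=0$.
\end{theorem}

The range in i) is the Quillen--Lichtenbaum range for $F$ itself. Case a) settles Matsukawa's conjecture for two-dimensional global fields of characteristic $p$ at all primes other than $p$. We do not treat the $p$-primary part, curves over number fields, or three-dimensional global fields.

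The paper is organized as follows. In Section \ref{prelim} we extend $A$, up to Morita equivalence, to an order $\cA$ of finite global dimension on a regular model of $F$. Localization reduces the theorem to a statement about $\cA$ and statements over the residue fields of the model. Section \ref{dimtwo} treats fields of cohomological dimension two, by splitting $A$ through a succession of algebras of prime degree. Sections \ref{hensel} and \ref{dvf} treat case b). There the moduli of $\cA$-modules are smooth, and this lets us pass to the closed fibre. In Section \ref{finite} we use the Kato conjecture, proved by Kerz and Saito, to bound the failure of Galois descent over a finite field. In Section \ref{closed} we compute this bound for a surface, by modifying $\cA$-modules at closed points until their moduli become smooth. The use of such modifications to kill obstructions comes from the work of de Jong and Lieblich on the period-index problem (\cite{dJ}, \cite{Li2}). Section \ref{final} completes the proof.

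\section{Preliminaries}\label{prelim}

Fix a prime $\ell$, invertible on all schemes considered. For a spectrum $Y$, write $Y\leq c$ if $\pi_nY=0$ for $n>c$. This condition is preserved by limits, extensions, retracts and filtered colimits. Put
$$\Phi(Y)=\fib\big(Y/\ell\to L_{K(1)}(Y/\ell)\big).$$
Since $L_{K(1)}(Y/\ell)=(Y/\ell)[v_1^{-1}]$, the functor $\Phi$ commutes with colimits, and $\Phi(Y)=Y/\ell$ if $Y$ is bounded above.

Let $\cA$ be a coherent algebra on a scheme $X$ which is quasi-projective over a noetherian ring. Let $K(\cA)$ be the connective $K$-theory of coherent locally projective $\cA$-modules. It is the connective cover of the $K$-theory $\mathbb K(\cA)$ of perfect complexes, and $\mathbb K$ satisfies Nisnevich descent. Put $\Phi(\cA)=\Phi(K(\cA))$.

We say that a field $E$ \emph{satisfies $QL_d$} if $\Phi(A)\leq d-3$ for every finite-dimensional simple $E$-algebra $A$. This passes to finite extensions of $E$ and implies $QL_{d+1}$.

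By restriction and transfer, $K(A)_{(\ell)}$ is unchanged if we replace $A$ by its $\ell$-primary component, or $E$ by its perfect closure. For a finite-dimensional algebra $\Lambda$ we have $K(\Lambda)/\ell\simeq K(\Lambda/\mathrm{rad}\,\Lambda)/\ell$ (\cite{We}). So $QL_d$ gives $\Phi(\Lambda)\leq d-3$ for all such $\Lambda$. If $X$ is a variety over a field $E$ with $\cd_\ell E<\infty$, then
\begin{equation}\label{hyper}
L\mapsto L_{K(1)}(K(\cA_L)/\ell)\ \text{ is an \'etale hypersheaf on }\Spec E
\end{equation}
by Thomason's theorem, in the form given in \cite[Theorem 7.14]{CM}.

Call $\cA$ \emph{regular} if $X$ is regular, $\cA$ is locally free over $\cO_X$, and the stalks of $\cA$ have finite global dimension. This is preserved by smooth base change and henselization. By Quillen's theorems, $K(\cA)=\mathbb K(\cA)$ is then the $K$-theory of all coherent $\cA$-modules and is homotopy invariant.

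\begin{lemma}\label{devissage}
Let $\cA$ be a regular algebra on an integral scheme $X$ of finite dimension, with generic fibre $A$. Suppose that the residue fields of the non-generic points of $X$ satisfy $QL_{d-1}$. Then $\Phi(\cA)\leq d-3$ if and only if $\Phi(A)\leq d-3$.
\end{lemma}

\begin{proof}
By localization and d\'evissage, the fibre of $\Phi(\cA)\to\Phi(A)$ has a finite filtration whose layers are sums of spectra $\Phi(B)$, with $B$ a simple algebra over one of these residue fields. So the fibre is $\leq d-4$.
\end{proof}

The next construction is known (cf. \cite{CI}, \cite{Li1}).

\begin{lemma}\label{model}
Let $X$ be regular and integral of dimension two. Let $A$ be a central simple algebra of degree $n=\ell^r$ over its function field. Suppose that $A$ extends to an Azumaya algebra outside a strict normal crossings divisor $D=D_1+\dots+D_s$. Then there is a regular algebra $\cA$ on $X$ with generic fibre $M_{n^s}(A)$.
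\end{lemma}

\begin{proof}
Let $\mathfrak X\to X$ be the regular stack obtained by extracting an $n$-th root $\mathfrak D_i$ of each $D_i$. The class of $A$ in $H^2(X\setminus D,\mu_n)$ has trivial residues along the $\mathfrak D_i$, since the ramification indices are $n$. By purity it extends to a $\mu_n$-gerbe $\mathfrak G$ on $\mathfrak X$. This is a regular tame stack with coarse space $\pi:\mathfrak G\to X$.

Over $X\setminus D$, the algebra $A$ is the endomorphism algebra of a twisted vector bundle of rank $n$. A reflexive extension $\mathscr E$ of this bundle to $\mathfrak G$ is locally free, as the dimension is two. Put
$$\mathscr P=\bigoplus_{0\leq a_i<n}\mathscr E\Big(\sum a_i\mathfrak D_i\Big),\qquad \cA=\pi_*\mathscr End(\mathscr P).$$
At each geometric point, the fibre of $\mathscr P$ contains every irreducible representation of the stabilizer on which $\mu_n$ has weight one. Since $\pi_*$ is exact, $\mathscr P$ is a projective generator of the twisted coherent sheaves over each affine open subset of $X$. So these sheaves are equivalent to coherent $\cA$-modules. Second syzygies on $\mathfrak G$ are locally free, hence projective over such open subsets. Finally $\cA$ is reflexive, hence locally free over $\cO_X$.
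\end{proof}

\section{Fields of cohomological dimension two}\label{dimtwo}

In this section we replace fields by their perfect closures when needed. A \emph{motive} over $E$ is an object of $DM^{\mathrm{eff}}(E,\Z_{(\ell)})$. Its value $N(W)$ on a smooth scheme or a field $W$ is regarded as a spectrum. Motives of smooth projective varieties generate this category under shifts and colimits (\cite{Bo}). If $Z$ is smooth projective of dimension $e$, duality gives
\begin{equation}\label{dual}
(N\otimes M(Z))(E)\simeq N(e)[2e](Z).
\end{equation}
We use the Beilinson--Lichtenbaum theorem (\cite{Vo}). It says that $\Z/\ell(q)$ is the truncation $\tau^{\leq q}$ of the direct image of $\mu_\ell^{\otimes q}$ to the Zariski site, and that $\Z_{(\ell)}(q)$ is the truncation $\tau^{\leq q+1}$ of its \'etale version.

For a central simple $E$-algebra $A$, let $\Z_A\subset\Z_{(\ell)}$ be the sheaf with transfers whose value on a connected $W$ is $\ind(A_{E(W)})\Z_{(\ell)}$. Put $Q_A=\Z_{(\ell)}/\Z_A$. It is killed by a power of $\ell$ and vanishes over $\bar E$. Kahn and Levine proved the following (\cite[Theorems 1, 2 and Corollary 1]{KL}, numbered as in the arXiv version).

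(A) The presheaf $W\mapsto K(A_W)_{(\ell)}$ has a descending filtration $f_q$, $q\geq0$, with layers $\Z_A(q)[2q]$. The value of $f_q$ on a field is $q$-connective.

(B) If $B$ has degree $\ell$ and $Y$ is its Severi--Brauer variety, then there is a map $M(Y)\to\Z_B$ whose fibre is $N(1)$ for some motive $N$.

(C) For such a $B$, the map $H^i(E,\Z_B(q))\to H^i(E,\Z_{(\ell)}(q))$ is bijective for $i\neq q$. For $i=q$ it is injective, and its cokernel embeds in $H^{q+2}(E,\mu_\ell^{\otimes(q+1)})$.

The first lemma is a form of Suslin's comparison theorem for higher Chow groups.

\begin{lemma}\label{high}
Let $N$ be a motive and $q\geq\cd_\ell E$. Then $N(q)(E)/\ell$ is the Galois hypercohomology of $N(q)(\bar E)/\ell$. In particular $(Q_A\otimes N)(q)(E)=0$.
\end{lemma}

\begin{proof}
Both sides commute with colimits in $N$, so we may take $N=M(Z)$ with $Z$ smooth projective of dimension $e$. Since $\cd_\ell E(Z)\leq q+e$, motivic and \'etale cohomology modulo $\ell$ agree in weight $q+e$, both on $Z$ and on $Z_{\bar E}$. Now use \eqref{dual}.
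\end{proof}

\begin{lemma}\label{coniveau}
Let $N$ be a motive, $q\geq0$, and $Z$ smooth projective over $E$. Suppose that $N(q+\dim z)(E(z))=0$ for every $z\in Z$, where $\dim z$ is the dimension of the closure of $z$. Then $(N\otimes M(Z))(q)(E)=0$.
\end{lemma}

\begin{proof}
By purity and cancellation, the $E_1$-terms of the coniveau spectral sequence for $N(q+\dim Z)(Z)$ vanish. Apply \eqref{dual}.
\end{proof}

\begin{prop}\label{acyclic}
If $q\geq0$ and $\cd_\ell E\leq q+1$, then $Q_A(q)(E)=0$.
\end{prop}

\begin{proof}
By a transfer argument we may assume $\mu_\ell\subset E$. We may also assume that $A$ has period $\ell^r$ with $r\geq1$. By \cite{MS}, the class $\ell^{r-1}[A]$ is a sum of $s$ classes of algebras of degree $\ell$. We use lexicographic induction on $(r,s)$, for all $E$ and $q$ at once.

Let $B$ be one of these $s$ algebras and $Y$ its Severi--Brauer variety. For every $y\in Y$, the pair $(r,s)$ drops over $E(y)$, and $\cd_\ell E(y)\leq q+\dim y+1$. By induction and (\ref{coniveau}), $(Q_A\otimes M(Y))(q)(E)=0$. By (B) and (\ref{high}), it follows that
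$$(Q_A\otimes\Z_B)(q)(E)=0.$$
By (C) and (\ref{coniveau}), $(Q_B\otimes M(Z))(q)(E)=0$ for every smooth projective $Z$. Hence $(Q_B\otimes N)(q)(E)=0$ for every motive $N$. Take $N=Q_A$ and use the triangle $\Z_B\to\Z_{(\ell)}\to Q_B$.
\end{proof}

Put $\Theta(A)=\fib(K(A)_{(\ell)}\to K^{\et}(A))$.

\begin{lemma}\label{theta}
Suppose that $\cd_\ell E\leq d$ with $d\geq1$.

i) $\Theta(A)$ has a finite descending filtration with layers $\Theta_0,\dots,\Theta_{d-1}$. There are fibre sequences $Q_A(q)[2q-1](E)\to\Theta_q\to C_q$ with $C_q\leq q-3$.

ii) For $c\geq-2$, we have $\Phi(A)\leq c$ if and only if $\Theta(A)\leq c-1$.
\end{lemma}

\begin{proof}
Hypersheafifying (A) gives a filtration of $K^{\et}(A)$ with layers $R\Gamma_{\et}(E,\Z_{(\ell)}(q))[2q]$. It is complete because $\cd_\ell E$ is finite. This gives the fibre sequences, with $C_q$ the fibre of the map from $\Z_{(\ell)}(q)[2q](E)$ to its \'etale version. We have $\pi_nC_q=H^{2q-n-2}(E,\Q_\ell/\Z_\ell(q))$ for $n\leq q-3$, and $\pi_nC_q=0$ otherwise. Together with (\ref{high}), this shows that $\Theta_q=0$ for $q\geq d$, and proves i).

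By \eqref{hyper}, there is a map $K^{\et}(A)/\ell\to L_{K(1)}(K(A)/\ell)$. Its fibre is the global sections of a hypersheaf with stalk $\Phi(\bar E)$, and $\Phi(\bar E)\leq-3$ by Suslin's computation of $K(\bar E)/\ell$. So $\pi_n(\Theta(A)/\ell)\cong\pi_n\Phi(A)$ for $n\geq-2$. Since the homotopy groups of $\Theta(A)$ are $\ell$-primary torsion, ii) follows.
\end{proof}

\begin{prop}\label{cdtwo}
i) If $\cd_\ell E\leq1$, then $E$ satisfies $QL_1$.

ii) If $\cd_\ell E\leq2$, then $E$ satisfies $QL_3$. Moreover $\pi_{-1}\Theta(A)$ embeds in $Q_A(E)$, compatibly with algebraic extensions of $E$.
\end{prop}

\begin{proof}
Apply (\ref{acyclic}) and (\ref{theta}) to the finite extensions of $E$. In case i), $\Theta(A)=C_0\leq-3$. In case ii), $\Theta_1=C_1\leq-2$, while $\Theta_0\leq-1$ and $\pi_{-1}\Theta_0=Q_A(E)$.
\end{proof}

We also record how $QL_d$ controls the reduced norm.

\begin{prop}\label{sk}
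Let $A$ be a central simple $E$-algebra.

i) Let $i\in\{1,2\}$. If $\cd_\ell E\leq i+2$ and $E$ satisfies $QL_{i+2}$, then $SK_i(A)_{(\ell)}=0$.

ii) If $\cd_\ell E\leq3$, then $\Nrd:K_2(A)_{(\ell)}\to K_2(E)_{(\ell)}$ is surjective.
\end{prop}

\begin{proof}
Let $X$ be the Severi--Brauer variety of $A$.

i) By (\ref{theta}), $K_i(A)_{(\ell)}\cong K_i^{\et}(A)$. The layers of $K^{\et}(A)$ with $q<i$ are $\leq i-1$. For $q>i$, the group $\pi_i$ of the $q$-th layer is $H_{\et}^{2q-i}(E,\Z_{(\ell)}(q))$. For $q=i+1$ it vanishes by the Beilinson--Lichtenbaum theorem. For $q\geq i+2$ it equals $H^{2q-i-1}(E,\Q_\ell/\Z_\ell(q))=0$. So we obtain an injective edge map
$$K_i(A)_{(\ell)}\to H^i_{\et}(E,\Z_{(\ell)}(i))=K_i(E)_{(\ell)}.$$
The edge map commutes with extension to $E(X)$. An element of $SK_i(A)$ vanishes over $E(X)$, and $K_i(E)\to K_i(E(X))$ is injective because $E$ is algebraically closed in $E(X)$ (\cite[Theorem 3.6]{Su} for $i=2$). So $SK_i(A)_{(\ell)}$ lies in the kernel of the edge map.

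ii) By (\ref{acyclic}), $H^2(E,\Z_A(2))=K_2(E)_{(\ell)}$. The degree map $M(X)\to\Z_A$ is surjective on zeroth homotopy sheaves. Hence $H^2(E,M(X)(2))\to K_2(E)_{(\ell)}$ is surjective. This means that $K_2(E)_{(\ell)}$ is generated by norms from residue fields of closed points of $X$. These fields split $A$, so such norms are reduced norms.
\end{proof}

\section{Henselian local rings}\label{hensel}

Let $R$ be a regular henselian local ring with residue field $k$. Let $X$ be a flat projective $R$-scheme with fibres of dimension at most one, and let $\cA$ be a regular algebra on $X$. For an $R$-algebra $B$, put $\cK(B)=K(\cA\otimes_RB)$. We first adapt the rigidity argument of Suslin, Gabber and Voevodsky (\cite{Ga}, \cite{SV}) to this functor.

\begin{lemma}\label{rigid}
Let $T$ be the henselization of a smooth $R$-algebra at a $k$-point. Then $\cK(R)/\ell\to\cK(T)/\ell$ is an equivalence.
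\end{lemma}

\begin{proof}
By induction on the relative dimension, we may assume that $T$ is the henselization of $R[t]$ at the origin of the closed fibre. Setting $t=0$ gives a retraction. A class in $\pi_j(\cK(T)/\ell)$ comes from an affine \'etale neighbourhood $W_1$ of the origin. Let $x$ be its pullback from $W_1$ to $W=W_1\times_RT$. The curve $W$ has two sections over $T$ which agree at the closed point: the section $s_0$ given by $t=0$, and the tautological section $s_1$. It suffices to prove $s_0^*x=s_1^*x$.

We first choose a compactification. Embed $W$ as an open subscheme of a finite $\mathbb P^1_T$-scheme $W^*$, and let $H$ be the Cartier divisor defined by $s_0$. The maps $H^1(W^*,\cO((n-1)H))\to H^1(W^*,\cO(nH))$ are surjections of finite $T$-modules, so they are bijective for large $n$. Then $\cO(nH)$ has a section which generates it along $H$. This gives $f:W^*\to\mathbb P^1_T$ with $f^{-1}(\infty)=nH$.

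The closed set $f(W^*\setminus W)$ misses $\infty$, so it lies in the zero set of a nonconstant monic polynomial. Let $O\subset\mathbb P^1_T$ be the affine complement of this zero set. Then $f^{-1}(O)\subset W$ is proper and quasi-affine over $O$, hence finite, and it contains both sections. Replace $W$ by $f^{-1}(O)$, and extend $W\to O$ to a finite map $\overline W\to\mathbb P^1_T$. Now $D=\overline W\setminus W$ is finite over $T$, and $\cO(H)$ is ample on $\overline W$.

Let $\Pic(\overline W,D)$ be the group of line bundles trivialized on $D$. After twisting by a large multiple of $H$, a trivialization extends to a global section. Its zero scheme is proper and lies in the smooth affine curve $W$, so it is finite and flat over $T$. Thus such divisors $Z\subset W$ generate $\Pic(\overline W,D)$.

The transfer $\mathrm{Tr}_{Z/T}(x|_Z)$ is additive in $Z$, by the additivity theorem and because line bundles on $Z$ are trivial. Two divisors with the same class are joined by a pencil which is finite and flat over $\mathbb A^1_T$. By homotopy invariance, we obtain a homomorphism
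$$\Pic(\overline W,D)/\ell^2\to\pi_j(\cK(T)/\ell),\qquad [s_0]-[s_1]\mapsto s_0^*x-s_1^*x.$$
By Kummer theory the source embeds in $H^2_c(W/T,\mu_{\ell^2})$. By proper base change, this group is computed on the closed fibre, where $[s_0]-[s_1]$ is zero.
\end{proof}

\begin{prop}\label{retract}
The map $\cK(R)/\ell\to\cK(k)/\ell$ has a retraction. Hence so does $\Phi(\cA)\to\Phi(\cA\otimes_Rk)$.
\end{prop}

\begin{proof}
Let $S_n\cV$ be the stack over $R$ of flags of length $n$ of coherent $\cA$-modules with locally projective graded pieces. It is algebraic, locally of finite type, with affine diagonal. Such a flag lifts locally along a square-zero extension, uniquely up to local isomorphism. The obstruction to a global lift lies in $H^2$ of a quasi-coherent sheaf, and vanishes because the fibres of $X$ have dimension at most one. So $S_n\cV$ is smooth.

A smooth algebraic stack with affine diagonal is left Kan extended from smooth algebras (\cite[Proposition A.0.4]{EHKSY}). Thus $S_n\cV(k)=\colim S_n\cV(B)$, over the sifted category of smooth $R$-algebras $B$ with a map to $k$. The realization of $S_\bullet\cV$ is $\Omega^\infty(\cK[1])$. On connective spectra, $\Omega^\infty$ is conservative and commutes with sifted colimits. So $\cK(k)=\colim\cK(B)$.

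Let $B^h$ be the henselization of $B$ at its $k$-point. By (\ref{rigid}), the required retraction is
$$\cK(k)/\ell=\colim\cK(B)/\ell\to\colim\cK(B^h)/\ell\simeq\cK(R)/\ell.\qedhere$$
\end{proof}

\section{Discretely valued fields and global fields}\label{dvf}

Let $R$ be an excellent henselian discrete valuation ring with field of fractions $E$ and residue field $k$. The first proposition follows the method of Suslin and Yufryakov for local fields (\cite{SY}).

\begin{prop}\label{dvr}
If $k$ satisfies $QL_d$, then $E$ satisfies $QL_{d+1}$.
\end{prop}

\begin{proof}
Let $A$ be a simple $E$-algebra. We may assume that it is central. A maximal $R$-order $\Lambda$ in $A$ is hereditary, hence regular. By (\ref{retract}) with $X=\Spec R$, we have $\Phi(\Lambda)\leq d-3$. Apply (\ref{devissage}) with $d+1$ in place of $d$.
\end{proof}

\begin{prop}\label{global}
A global function field $L$ satisfies $QL_2$.
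\end{prop}

\begin{proof}
It suffices to treat a central simple $L$-algebra $A$ of $\ell$-power degree. By class field theory there is a place $v$ such that $A$ keeps its index over the henselization $L_v$. So $Q_A(L)\cong Q_A(L_v)$. By (\ref{cdtwo}), $\Theta(A)\leq-1$ and $\pi_{-1}\Theta(A)$ embeds in $\pi_{-1}\Theta(A_{L_v})$. The field $L_v$ satisfies $QL_2$ by (\ref{cdtwo}) and (\ref{dvr}), so the last group is zero by (\ref{theta}). Hence $\Theta(A)\leq-2$ and $\Phi(A)\leq-1$.
\end{proof}

The next statement has the same form as the period-index theorem of Harbater, Hartmann and Krashen (\cite{HHK}).

\begin{prop}\label{curves}
Let $d\geq3$. If $k$ satisfies $QL_{d-2}$ and $k(t)$ satisfies $QL_{d-1}$, then $E(t)$ satisfies $QL_d$.
\end{prop}

\begin{proof}
Let $A$ be a central simple algebra of $\ell$-power degree over a finite extension $F$ of $E(t)$. By resolution of singularities (\cite{Lip}) and (\ref{model}), there are a regular flat projective model $X$ of $F$ over $R$ and a regular algebra $\cA$ on $X$ whose generic fibre is Morita equivalent to $A$. The residue field of a non-generic point of $X$ is finite over $k$, $k(t)$ or $E$. So it satisfies $QL_{d-1}$, using (\ref{dvr}). By (\ref{devissage}), it suffices to show $\Phi(\cA)\leq d-3$.

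Let $i:X_0\to X$ be the closed fibre and $\cA_0=i^*\cA$. The map $\Phi(\cA)\to\Phi(\cA_0)$ has a retraction by (\ref{retract}). The fibre of $K(\cA_0)\to\mathbb K(\cA_0)$ is $\leq-2$, so the fibre of $\Phi(\cA_0)\to\Phi(\mathbb K(\cA_0))$ is $\leq-1$. Therefore
$$\rho:\Phi(\cA)\to\Phi(\mathbb K(\cA_0))$$
is injective on $\pi_n$ for $n\geq0$.

Let $\cF$ be the Nisnevich sheaf $U\mapsto\Phi(\cA_U)$ on $X$. By Nisnevich descent on $X_0$, the map $\rho$ factors through the global sections of $i^*\cF$. The stalks of $i^*\cF$ are the spectra $\Phi(\cA\otimes\cO^h_{U,x})$, with $U$ \'etale over $X$ and $x$ above $X_0$. By (\ref{retract}) applied to $\cO^h_{U,x}$, such a stalk is a retract of $\Phi(\cA\otimes\kappa(x))\leq d-4$. So the global sections of $i^*\cF$ are $\leq d-4$. Hence $\rho$ is both zero and injective on $\pi_n$ for $n\geq d-3$.
\end{proof}

\section{Finite fields}\label{finite}

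Let $k$ be a finite field with Frobenius $\phi$. Let $\cF$ be a functor from finite extensions of $k$ to spectra, and put $\cF(\bar k)=\colim\cF(k')$. Define
$$\Psi(\cF)=\fib\big(\cF(k)\to\cF(\bar k)^{h\phi}\big),\qquad \cF(\bar k)^{h\phi}=\fib(1-\phi).$$
If the homotopy groups are torsion, then $\cF(\bar k)^{h\phi}$ is the Galois hypercohomology. So $\Psi$ measures the failure of Galois descent.

For a smooth $k$-scheme $W$, let $\pi_0W$ be its \'etale scheme of connected components. The rule $M(W)\mapsto M(\pi_0W)$ extends to a colimit-preserving functor $L\pi_0$ on motives, with a natural map $N\to L\pi_0N$ (\cite[\S2.3]{AB}). As a presheaf, $L\pi_0N$ factors through $W\mapsto\pi_0W$. The following is a reformulation of the theorem of Kerz and Saito; compare \cite{KeS}.

\begin{lemma}\label{kato}
For every motive $N$ over $k$, the map $\Psi(N/\ell)\to\Psi(L\pi_0N/\ell)$ is an equivalence.
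\end{lemma}

\begin{proof}
Both sides commute with colimits. So let $N=M(Y)$ with $Y$ smooth, projective and connected of dimension $e$. By \eqref{dual} and the Beilinson--Lichtenbaum theorem,
$$\pi_n\Psi(N/\ell)=H^{e-n-2}_{\mathrm{Zar}}\big(Y,\mathscr H^{e+1}(\mu_\ell^{\otimes e})\big).$$
This is the Kato homology group $KH_{n+2}(Y,\Z/\ell)$. It vanishes for $n+2\neq0$ by \cite[Theorem 0.4]{KS}. Since $N(k)$ and $N(\bar k)$ are connective,
$$\pi_{-2}\Psi(N/\ell)=H^1(k,CH_0(Y_{\bar k})/\ell).$$
On a connected smooth projective variety over $\bar k$, zero-cycles of degree zero form a divisible group. So this group does not change when $Y$ is replaced by $\pi_0Y$.
\end{proof}

Let $\cC_k$ be the category of nonempty, geometrically connected, smooth quasi-projective $k$-schemes. For a presheaf $\cF$ of spaces or spectra on $\cC_k$, put
$$|\cF|_k=\colim_{W\in\cC_k^{\mathrm{op}}}\cF(W).$$
If $\cF$ is a presheaf on all connected smooth quasi-projective $k$-schemes, let $\sh\cF$ be its left Kan extension along $\pi_0$. Then
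$$(\sh\cF)(k')=|\cF|_{k'}.$$
Indeed, the left side is a colimit over pairs $(W,\Spec k'\to\pi_0W)$, and the base change $W\times_{\pi_0W}k'$ shows that the objects of $\cC_{k'}$ are cofinal.

\begin{prop}\label{descent}
Let $\cA$ be a regular algebra on a smooth projective $k$-variety, and put $\cK(W)=K(\cA_W)$. Then $\Psi(\cK/\ell)$ is a retract of $\Psi((\sh\cK)/\ell)$.
\end{prop}

\begin{proof}
The presheaf $\cK$ satisfies Nisnevich descent, homotopy invariance and the projective bundle formula. So it is the zeroth term of a motivic spectrum. Its slice tower $f_q\cK$ is induced by the slice tower of that spectrum, and agrees with the homotopy coniveau tower (\cite[Theorems 7.1.1 and 9.0.3]{Le}). Slices of motivic spectra are modules over motivic cohomology (\cite{Le}, \cite{Pe}), and so come from Voevodsky's category after localization at $\ell$ (\cite[Theorem 5.8]{HKO}). Thus the $q$-th layer of $\cK_{(\ell)}$ is $N_q(q)$ for a motive $N_q$.

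The spectrum $f_q\cK(k')$ is the realization of a simplicial spectrum whose $n$-th term is the value of $\cK$ on $\Delta^n_{k'}$ with supports of codimension at least $q$ in good position. These terms are connective, and vanish for $n<q$. So $\Psi(f_q\cK/\ell)$ is $(q-2)$-connective. By (\ref{high}) it is independent of $q\geq1$, hence zero. With (\ref{kato}), this shows that
$$\cK\to N_0\to L\pi_0N_0$$
becomes an equivalence after applying $\Psi(-/\ell)$. The target factors through $\pi_0$. By adjunction, the composite factors through $(\sh\cK)\circ\pi_0$.
\end{proof}

We need three properties of $|\cF|=|\cF|_k$ for presheaves of spaces.

\begin{lemma}\label{shape}
i) The functor $|-|$ commutes with colimits and finite products, and inverts $\mathbb A^1$-homotopy equivalences.

ii) Let $\cF'\to\cF$ be a map such that $W\times_\cF\cF'$ is represented by an object of $\cC_k$ for every $W\to\cF$ with $W\in\cC_k$. Then $|\cF'|\simeq|\cF|$.

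iii) If $\cF=[Y/GL_r]$ with $Y\in\cC_k$, then $|\cF|$ is contractible.
\end{lemma}

\begin{proof}
The category $\cC_k$ has finite products, so its opposite is sifted. The colimit of a representable presheaf is contractible, and $\mathbb A^1\in\cC_k$. This gives i). For ii), write $\cF$ as a colimit of representable presheaves and pull back to $\cF'$. For iii), apply ii) to $Y\to\cF$.
\end{proof}

\section{Modifications at closed points}\label{closed}

Let $S$ be a geometrically connected smooth projective surface over a finite field $k$ of characteristic $p$, with canonical bundle $\omega$. Let $\cA$ be a regular algebra on $S$ which is Azumaya of degree $N$ on a dense open subset $U$, with $p\nmid N$. Put $\cK(W)=K(\cA_W)$. Ranks and traces are taken over $\cO_S$.

Let $\mathrm{Coh}(\cA)$ be the stack of flat families of coherent $\cA$-modules. By the theory of Quot schemes, each of its quasi-compact open substacks is $[Y/GL_r]$ with $Y$ quasi-projective. Let $\cV$ be the open substack of locally projective modules.

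For a coherent $\cA$-module $V$ of rank prime to $p$, the composite
$$H^i(S,\cO)\to\Ext^i_\cA(V,V)\xrightarrow{\ \mathrm{tr}\ }H^i(S,\cO)$$
is multiplication by the rank, so the trace is surjective. Let $\cM\subset\mathrm{Coh}(\cA)$ be the locus where the rank is prime to $p$ and $\dim\Ext^2_\cA(V,V)\leq h^2(S,\cO)$. It is open by semicontinuity.

\begin{lemma}\label{smooth}
The stack $\cM_{\mathrm{red}}$ is smooth over $k$.
\end{lemma}

\begin{proof}
The trace sends the obstruction to deforming $V$ to the obstruction to deforming its determinant, and on $\Ext^1$ it describes the effect of a change of deformation on the determinant (\cite[Theorem 4.5.3]{HL}, \cite{LO}). On $\cM$ the trace is injective on $\Ext^2$ and surjective on $\Ext^1$. So $\det:\cM\to\Pic_{S/k}$ is smooth. The scheme $(\Pic_{S/k})_{\mathrm{red}}$ is smooth because $k$ is perfect, and its inverse image is $\cM_{\mathrm{red}}$.
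\end{proof}

\begin{lemma}\label{modify}
Consider a bounded family of locally projective $\cA$-modules, of a fixed rank which is prime to $p$ and greater than $N^2$. There is a finite reduced subscheme $Z\subset U$ such that every geometric member $V$ of the family has a surjection $V\to\cA|_Z$ with kernel in $\cM$.
\end{lemma}

\begin{proof}
Put $H(V)=\Hom(\mathscr End_\cA V,\omega)$. Over $U$ the trace pairing is perfect, so an element $\theta\in H(V)$ gives a map $V|_U\to(V\otimes\omega)|_U$. Call $\theta$ \emph{scalar} if this map is multiplication by a $2$-form $\eta$. In that case $\theta(\mathrm{id})=\mathrm{rk}(V)\eta$, so $\eta$ is regular on $S$. Hence the scalar elements form a space of dimension at most $h^0(S,\omega)=h^2(S,\cO)$.

Let $V'$ be the kernel of a surjection $V\to\cA|_Z$, and put $P=R\mathscr Hom_\cA(V',V')$. By Serre duality, $\Ext^2_\cA(V',V')$ is dual to $H^0(S,P^\vee\otimes\omega)$. Outside $Z$, the complex $P$ is the vector bundle $\mathscr End_\cA V$. On $U$, the trace identifies $P^\vee$ with $P$. In particular $P^\vee$ has no cohomology sheaves in negative degrees. It follows that
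$$\Ext^2_\cA(V',V')^\vee=\{\theta\in H(V):\theta(V')\subset V'\otimes\omega\text{ on }U\}.$$
So we must arrange that only scalar elements preserve $V'$.

The pairs $(V,\theta)$ form a bounded family. Being scalar at a given closed point is a closed condition on this family. By noetherianity, every dense open subset of $U$ contains a finite set of closed points such that any $\theta$ which is scalar at these points is scalar. Let $h$ bound the dimensions of the spaces $H(V)$. Choose $h$ disjoint sets $Z_1,\dots,Z_h$ of this kind, and let $Z$ be their union.

Given $V$, we choose the surjection on $Z_1,\dots,Z_h$ in turn. Suppose that a non-scalar $\theta$ preserves the kernels chosen on $Z_1,\dots,Z_{i-1}$. Take a geometric point $z$ of $Z_i$ where $\theta$ is not scalar. By Morita equivalence, the kernels of surjections $V(z)\to\cA(z)$ correspond to the subspaces of codimension $N$ in a vector space of dimension greater than $N$. One of them is not preserved by $\theta(z)$, and we choose it. All other choices are arbitrary. At each step, either only scalar elements remain or the dimension drops. After $h$ steps only scalar elements remain.
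\end{proof}

\begin{lemma}\label{constant}
Let $\cV_0\subset\cV$ be a quasi-compact, geometrically connected open substack. Then the map $|\cV_0|\to\Omega^\infty|\cK|$ is homotopic to a constant map.
\end{lemma}

\begin{proof}
Choose $r\geq2$ such that the modules $V\oplus\cA^r$, for $V\in\cV_0$, have rank prime to $p$. Let $Z$ be given by (\ref{modify}) for these modules. Let $\cV_0'$ be the stack of modules $V\in\cV_0$ together with a surjection $V\oplus\cA^r\to\cA|_Z$ whose kernel $V'$ lies in $\cM$. It is open in a vector bundle over $\cV_0$ and meets every fibre. So it is quasi-compact and geometrically connected, and $|\cV_0'|\simeq|\cV_0|$ by (\ref{shape}).

The map $V\mapsto V'$ sends $\cV_0'$ into a quasi-compact, geometrically connected open substack $\cM_0\subset\cM$. On $\cC_k$, the stacks $\cM_0$ and $(\cM_0)_{\mathrm{red}}$ define the same presheaf. So $|\cM_0|$ is contractible by (\ref{smooth}) and (\ref{shape}).

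Flat families of coherent $\cA$-modules are perfect, so there is a map $\cM_0\to\Omega^\infty\cK$. By additivity, on $\cV_0'$ we have a homotopy of maps to $\Omega^\infty\cK$,
$$[V]\simeq[V']+[\cA|_Z]-r[\cA].$$
After applying $|-|$, the first term on the right factors through $|\cM_0|$, and the other two are constant.
\end{proof}

\begin{prop}\label{discrete}
i) $\pi_n|\cK|_k=0$ for $n\neq0$.

ii) For every finite extension $k'/k$, the map $\pi_0|\cK|_k\to\pi_0|\cK|_{k'}$ is injective.
\end{prop}

\begin{proof}
i) The map $S_n\cV\to\cV^n$ which takes a flag to its graded pieces is an $\mathbb A^1$-homotopy equivalence. Its inverse is given by direct sums, and the homotopy is the Rees construction $V_j\mapsto\sum_{i\leq j}t^iV_i[t]$. By (\ref{shape}), the simplicial space $|S_\bullet\cV|$ is therefore the bar construction on the monoid $(|\cV|,\oplus)$. Since $\Omega^\infty$ commutes with sifted colimits of connective spectra, $\Omega^\infty|\cK|$ is the group completion of $|\cV|$. By the group completion theorem (\cite{McS}),
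$$H_*(\Omega^\infty|\cK|)=H_*(|\cV|)[(\pi_0|\cV|)^{-1}].$$

The space $|\cV|$ is the filtered colimit of the spaces $|\cV_1|$ with $\cV_1$ quasi-compact open. Each $|\cV_1|$ is the disjoint union of the $|\cV_0|$, where $\cV_0$ runs over the components of $\cV_1$ which are geometrically connected. By (\ref{constant}), the map $H_n(|\cV|)\to H_n(\Omega^\infty|\cK|)$ is zero for $n>0$. Every class in the target is a translate of a class in the image, so the target is zero. A connected acyclic loop space is contractible. This proves i).

ii) The group $\pi_0|\cK|_k$ is the group completion of $\pi_0|\cV|_k$. Let $V_1,V_2$ be families over objects of $\cC_k$ whose classes agree over $k'$. Then there is a locally projective $\cA_{\bar k}$-module $P$ such that $V_1\oplus P$ and $V_2\oplus P$ lie in the same connected component of $\cV_{\bar k}$. The module $P$ is defined over a finite extension of $k$. Let $P_0$ be its direct image on $S$. As $P$ is a direct summand of $(P_0)_{\bar k}$, we may replace $P$ by $P_0$.

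Now $V_1\oplus P_0$ and $V_2\oplus P_0$ lie in a connected quasi-compact open substack of $\cV$. It is geometrically connected, because an object of $\cC_k$ maps to it. By (\ref{constant}), $V_1$ and $V_2$ have the same class in $\pi_0|\cK|_k$.
\end{proof}

\section{The main theorem}\label{final}

\begin{theorem}\label{ql}
Let $(F,d)$ be as in a) or b) of Theorem \ref{intro}, and let $\ell\neq p$. Then $F$ satisfies $QL_d$.
\end{theorem}

\begin{proof}
a) Finite extensions of $F$ are fields of the same kind. So it suffices to show $\Phi(A)\leq0$ for a central simple $F$-algebra $A$ of $\ell$-power degree. Let $k$ be the field of constants of $F$. By resolution of singularities and (\ref{model}), there are $S$ and $\cA$ as in Section \ref{closed} such that the generic fibre of $\cA$ is Morita equivalent to $A$. The residue fields of the non-generic points of $S$ satisfy $QL_2$, by (\ref{cdtwo}) and (\ref{global}). By (\ref{devissage}), it suffices to show $\Phi(\cA)\leq0$.

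By \eqref{hyper}, there is a fibre sequence
$$\Psi(\cK/\ell)\to\Phi(\cA)\to\Phi(\cA_{\bar k})^{h\phi}.$$
The function field of $S_{\bar k}$ has $\ell$-cohomological dimension two, and its other residue fields have dimension at most one. So $\Phi(\cA_{\bar k})\leq0$ by (\ref{cdtwo}) and (\ref{devissage}). Hence the right term is $\leq0$.

By (\ref{discrete}), applied over all finite extensions of $k$, the functor $\sh\cK$ takes values in abelian groups, and $(\sh\cK)(k)\to(\sh\cK)(\bar k)$ is injective. So $\Psi(\sh\cK)\leq-1$, and $\Psi((\sh\cK)/\ell)\leq0$. By (\ref{descent}), the left term is $\leq0$. Hence $\Phi(\cA)\leq0$.

b) We claim that an $m$-dimensional local field $E$ with last residue characteristic $p$ satisfies $QL_{m+1}$, and that $E(t)$ satisfies $QL_{m+2}$. For $m=0$ this is (\ref{cdtwo}) and (\ref{global}). The inductive step is given by (\ref{dvr}) and (\ref{curves}). Finally, $F$ is a finite extension of such a field $E(t)$.
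\end{proof}

\begin{theorem}\label{main}
Let $(F,d)$ be as in a) or b) of Theorem \ref{intro}, and let $A$ be a central simple $F$-algebra. For $\ell\neq p$, the map $K_n(A)_{(\ell)}\to K_n^{\et}(A)$ is bijective for $n\geq d-2$ and injective for $n=d-3$. Suppose further that $p\nmid\ind(A)$. If $d\leq4$, then $SK_2(A)=0$. If $d=3$, then $\Nrd:K_2(A)\to K_2(F)$ is an isomorphism and $SK_1(A)=0$.
\end{theorem}

\begin{proof}
For $\ell\neq p$ we have $\cd_\ell F\leq d$. By (\ref{ql}) and (\ref{theta}), $\Theta(A)\leq d-4$. This is the first assertion. The kernels and cokernels of the reduced norms are killed by $\ind(A)$. So the other assertions can be checked at the primes $\ell$ dividing $\ind(A)$, where they follow from (\ref{ql}) and (\ref{sk}).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} J. Ayoub and L. Barbieri-Viale, \emph{$1$-motivic sheaves and the Albanese functor}, J. Pure Appl. Algebra 213 (2009).

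\bibitem{Bh} N. Bhaskhar, \emph{Reduced Whitehead groups of prime exponent algebras over $p$-adic curves}, Doc. Math. 26 (2021).

\bibitem{Bo} M. Bondarko, \emph{$\Z[1/p]$-motivic resolution of singularities}, Compos. Math. 147 (2011).

\bibitem{CI} D. Chan and C. Ingalls, \emph{Non-commutative coordinate rings and stacks}, Proc. London Math. Soc. 88 (2004).

\bibitem{CM} D. Clausen and A. Mathew, \emph{Hyperdescent and \'etale $K$-theory}, Invent. Math. 225 (2021).

\bibitem{dJ} A. J. de Jong, \emph{The period-index problem for the Brauer group of an algebraic surface}, Duke Math. J. 123 (2004).

\bibitem{EHKSY} E. Elmanto, M. Hoyois, A. Khan, V. Sosnilo and M. Yakerson, \emph{Modules over algebraic cobordism}, Forum Math. Pi 8 (2020).

\bibitem{Ga} O. Gabber, \emph{$K$-theory of Henselian local rings and Henselian pairs}, Contemp. Math. 126 (1992).

\bibitem{HHK} D. Harbater, J. Hartmann and D. Krashen, \emph{Applications of patching to quadratic forms and central simple algebras}, Invent. Math. 178 (2009).

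\bibitem{HKO} M. Hoyois, S. Kelly and P. A. {\O}stv{\ae}r, \emph{The motivic Steenrod algebra in positive characteristic}, J. Eur. Math. Soc. 19 (2017).

\bibitem{HL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem{KL} B. Kahn and M. Levine, \emph{Motives of Azumaya algebras}, J. Inst. Math. Jussieu 9 (2010); arXiv:0710.1614.

\bibitem{KeS} S. Kelly and S. Saito, \emph{Weight homology of motives}, Int. Math. Res. Not. (2017).

\bibitem{KS} M. Kerz and S. Saito, \emph{Cohomological Hasse principle and motivic cohomology for arithmetic schemes}, Publ. Math. IH\'ES 115 (2012).

\bibitem{Le} M. Levine, \emph{The homotopy coniveau tower}, J. Topol. 1 (2008).

\bibitem{Li1} M. Lieblich, \emph{Period and index in the Brauer group of an arithmetic surface}, J. Reine Angew. Math. 659 (2011).

\bibitem{Li2} M. Lieblich, \emph{The period-index problem for fields of transcendence degree $2$}, Ann. of Math. 182 (2015).

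\bibitem{LO} M. Lieblich and M. Olsson, \emph{Deformation theory of perfect complexes and traces}, Ann. K-Theory 7 (2022).

\bibitem{Lip} J. Lipman, \emph{Desingularization of two-dimensional schemes}, Ann. of Math. 107 (1978).

\bibitem{Ma} H. Matsukawa, \emph{Twisted $K$-theory and reduced norms over global and higher local fields}, arXiv:2611.29825 (2026).

\bibitem{McS} D. McDuff and G. Segal, \emph{Homology fibrations and the ``group-completion'' theorem}, Invent. Math. 31 (1976).

\bibitem{MS} A. Merkurjev and A. Suslin, \emph{$K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982).

\bibitem{MS2} A. Merkurjev and A. Suslin, \emph{Motivic cohomology of the simplicial motive of a Rost variety}, J. Pure Appl. Algebra 214 (2010).

\bibitem{Pe} P. Pelaez, \emph{Multiplicative properties of the slice filtration}, Ast\'erisque 335 (2011).

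\bibitem{Su} A. Suslin, \emph{Torsion in $K_2$ of fields}, $K$-Theory 1 (1987).

\bibitem{SV} A. Suslin and V. Voevodsky, \emph{Singular homology of abstract algebraic varieties}, Invent. Math. 123 (1996).

\bibitem{SY} A. Suslin and A. Yufryakov, \emph{$K$-theory of local division algebras}, Dokl. Akad. Nauk SSSR 288 (1986).

\bibitem{Vo} V. Voevodsky, \emph{On motivic cohomology with $\Z/l$-coefficients}, Ann. of Math. 174 (2011).

\bibitem{We} C. Weibel, \emph{Mayer--Vietoris sequences and mod $p$ $K$-theory}, Lecture Notes in Math. 966, Springer, 1982.

\end{thebibliography}

\end{document}
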